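\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\SUT}{SU_2}
\DeclareMathOperator{\UT}{U_2}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
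\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Clifford+$T$ group and the hardness of optimal approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 81P65; Secondary 11R52, 68Q17}
\keywords{Clifford group, $T$ gate, golden gates, approximate synthesis, NP-hardness}

\begin{abstract}
For $U\in\SUT$ and $\varepsilon>0$, let $\cT_\varepsilon(U)$ be the least number of $T$ gates in a single-qubit Clifford+$T$ circuit that approximates $U$ to within $\varepsilon$. We prove that computing $\cT_\varepsilon(U)$ is NP-hard under nonuniform polynomial-time reductions. It stays hard if an additive error $\cT_\varepsilon(U)^{1-\eta}$ is allowed, for any fixed $\eta>0$. Thus optimal synthesis of arbitrary single-qubit gates has no polynomial-time algorithm unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, and no polynomial-time quantum algorithm unless $\mathrm{NP}\subseteq\mathrm{BQP/poly}$. No unproved number-theoretic hypothesis is used.
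\end{abstract}

\maketitle

\section{Introduction}

For $n\ge 8$ divisible by $4$, put $\zeta_n=e^{2\pi i/n}$ and $R_n=\Z[\zeta_n,1/2]$. The Clifford gates and $T_n=\operatorname{diag}(1,\zeta_n)$ generate the Clifford-cyclotomic group $\G_n\le\UT(R_n)$. The group $\G_8$ is the \emph{Clifford+$T$ group}, with $T=T_8$. The \emph{$T$-count} of $V\in\G_8$ is the least number of letters $T$ in a word in $T$ and the Clifford gates that represents $V$. For $U\in\SUT$ and $\varepsilon>0$ set
\[
\cT_\varepsilon(U)=\min\{T\text{-count of }V : V\in\G_8,\ \|U-e^{i\theta}V\|_{\rm op}\le\varepsilon\text{ for some }\theta\in\R\}.
\]
As an input to an algorithm, $\varepsilon$ is a rational number and $U$ is a nonzero integral quaternion divided by its length.

The arithmetic of the groups $\G_n$ has been studied largely in order to find such approximations efficiently. We recall where the problem stands.

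\begin{theorem}\label{known}
\begin{enumerate}[\upshape (a)]
\item We have $\G_8=\UT(R_8)$, and a word of least $T$-count for a given element of $\G_8$ can be found in polynomial time \cite{KMM}. The group $\G_n$ is arithmetic exactly for $n=8,12,16,24$ \cite{IJKLZ}.
\item For diagonal $U$, an algorithm with a factoring oracle finds an optimal approximation. It runs in polynomial time under a heuristic hypothesis on primes \cite{RS}.
\item For most $U$ we have $\cT_\varepsilon(U)=(3+o(1))\log_2(1/\varepsilon)$ \cite{PS}. A heuristic polynomial-time algorithm reaches $T$-count $(7+o(1))\log_2(1/\varepsilon)$ \cite{St}.
\item Given an integer $M$ and a ball in $S^3$, the problem of finding $x\in\Z^4$ with $|x|^2=M$ and $x/\sqrt M$ in the ball is NP-complete under randomized reductions \cite[\S2]{PS}.
\end{enumerate}
\end{theorem}

Sarnak \cite{Sa} and Parzanchevski and Sarnak \cite{PS} raised the problem of finding the shortest circuit in an arbitrary ball. On the evidence of (d), the latter suggested that this problem is hard. Sardari \cite{Sar} proved an analogue of (d) with congruence conditions. These results do not apply to any fixed gate set. The integer $M$ is manufactured from the instance of the NP-complete problem, whereas for Clifford+$T$ the norm must be a power of one fixed prime. Known hardness results for the $T$-count, such as \cite{WA}, need an unbounded number of qubits.

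Our main result establishes hardness for Clifford+$T$ itself, on one qubit. A \emph{nonuniform reduction} is a many-one reduction computed in polynomial time with polynomial advice.

\begin{theorem}\label{main}
Fix $\eta>0$. Given $U$, $\varepsilon$, and an integer $t\le 2.7\log_2(1/\varepsilon)$, it is NP-hard under nonuniform reductions to distinguish the following cases:
\begin{enumerate}[\upshape (a)]
\item some $V\in\G_8$ of $T$-count at most $t$ satisfies $\|U-V\|_{\rm op}\le\varepsilon$;
\item $\cT_\varepsilon(U)>t+t^{1-\eta}$.
\end{enumerate}
\end{theorem}

The theorem therefore holds whether or not global phases are ignored. With $t$ in unary, the question whether $\cT_\varepsilon(U)\le t$ lies in NP, so it is NP-complete under nonuniform reductions.

\begin{corollary}
Suppose that for some $\eta>0$ an algorithm finds, in polynomial time, an $\varepsilon$-approximation to any $U$ with $T$-count at most $\cT_\varepsilon(U)+\cT_\varepsilon(U)^{1-\eta}$.
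\begin{enumerate}[\upshape (a)]
\item If the algorithm is deterministic or randomized, then $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\item If it is quantum, or uses a factoring oracle, then $\mathrm{NP}\subseteq\mathrm{BQP/poly}$.
\end{enumerate}
\end{corollary}

As in \cite{PS}, we encode subset sums in the angles of points on a circle. For a fixed gate set two new problems arise.

First, we need a circle carrying exponentially many words of $T$-count $t$, at prescribed angles. Our circle has radius about $2^{-3t/8}$, well below the typical spacing $2^{-t/3}$ of such words. Finding it amounts to solving a norm equation in a very short interval. We do this in Sections \ref{primes} and \ref{norms} by allowing the CM field of the circle to vary.

Second, other words of comparable $T$-count must be kept away from the circle. In Section \ref{lattices} we place the circle in a random lattice. Section \ref{pade} uses Pad\'e approximants to bound the number of candidates for such words, and Section \ref{near} eliminates them or shows them to be harmless. The reduction is given in Section \ref{proof}.

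\section{The Clifford+$T$ group and quaternion lattices}

Let $F=\Q(\sqrt2)$, $\fp=(\sqrt2)$, and $R=\OO_F[1/2]$. The ring $R$ is a principal ideal domain. Its primes are the odd primes of $F$, and each has norm at least $7$. Write $|\cdot|_1$ and $|\cdot|_2$ for the real absolute values, the first coming from $F\subset\R$. Put
\[
|r|_\fp=2^{-\val_\fp r},\qquad \|r\|=|r|_1|r|_2|r|_\fp .
\]
For $0\ne r\in R$, the product formula gives $\|r\|=\#(R/rR)$.

\begin{lemma}\label{box}
Let $0\ne w\in R$, and let $\mathcal X$ be a subset of a coset of $wR$. Suppose that $|r-r'|_v\le\alpha_v$ for all $r,r'\in\mathcal X$ and $v\in\{1,2,\fp\}$. Then $\#\mathcal X\le1+\alpha_1\alpha_2\alpha_\fp/\|w\|$.
\end{lemma}
\begin{proof}
Distinct points of $\mathcal X$ satisfy $|r-r'|_1\ge\|w\|/(\alpha_2\alpha_\fp)$.
\end{proof}

Let $\HH=(-1,-1)_F$. This algebra is split at every finite prime and has class number one \cite{V}. We identify the unit sphere of $\HH\otimes_F\R$ with $\SUT$. For $U,V\in\SUT$, the distance up to phase is the Euclidean distance from $U$ to the nearer of $\pm V$.

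\begin{definition}
Let $B\cong\HH$. An $\OO_F$-lattice $L\subset B$ is \emph{normal} if each completion has the form $\mathcal M\alpha$, with $\mathcal M$ a maximal order and $\nrd\alpha$ a unit. A \emph{word} of $L$ is an element $x\in L[1/2]$ with $\nrd x\in\{1,2+\sqrt2\}$. Its \emph{height} is
\[
\hgt(x)=\val_\fp(\nrd x)+2\min\{r:\sqrt2^{\,r}x\in L\}.
\]
\end{definition}

\begin{proposition}\label{dictionary}
For each normal lattice $L\subset B$ there is a linear isometry $\iota:B\otimes_F\R\to\HH\otimes_F\R$ with the following properties. The map $x\mapsto\iota(x)/\sqrt{\nrd x}$ sends the words of $L$ onto $\G_8$ modulo phases. It takes height to $T$-count, and it sends words of norm $1$ into $\G_8$ itself.
\end{proposition}
\begin{proof}
First let $L=\OO$ be the maximal order of $\HH$ containing the binary octahedral group. The group $\OO[1/2]^\times/R^\times$ acts on the $3$-regular tree at $\fp$. The stabilizer of the vertex $\OO_\fp$ is the projective Clifford group, which permutes the three neighbors transitively. The gate $T$ is represented by an element of $\OO$ of norm $2+\sqrt2$, so it moves this vertex to a neighbor. Induction on distance shows that the group is $\G_8$ modulo phases, and that the $T$-count is the distance by which $\OO_\fp$ is moved. This distance is the height.

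The totally positive units of $R$ are represented modulo squares by $1$ and $2+\sqrt2$, so every class contains a word. The words of norm $1$ form $\SUT(R_8)\subset\G_8$.

In general, identify $B$ with $\HH$. Since the class number is one, $L=\gamma_1\OO\gamma_2$. The number $\nrd(\gamma_1\gamma_2)$ is a totally positive unit of $\OO_F$, hence a square, and we may rescale it to $1$. Take $\iota(x)=\gamma_1^{-1}x\gamma_2^{-1}$.
\end{proof}

For a vertex $v$ of the tree at an odd prime $\fq$, write $\OO_v$ for its maximal order.

\begin{lemma}\label{three}
Suppose that $v_1,v_2,v_3$ lie in three different directions from $v$, each at distance at least $r\ge1$. An element of trace $0$ lying in all three orders $\OO_{v_i}$ lies in $\fq^r\OO_v$.
\end{lemma}
\begin{proof}
By convexity the element lies in $\OO_v$, and in the orders of three vertices at distance exactly $r$ from $v$ in these directions. So modulo $\fq^r$ it preserves three lines that are distinct modulo $\fq$. It is therefore scalar modulo $\fq^r$, and the scalar is $0$ because $\fq$ is odd.
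\end{proof}

\section{Subset sums and primes in sectors}\label{primes}

We reduce from the NP-complete problem of exact cover by $3$-sets. The weights must depend only on the size of the instance, as in \cite{Lo}.

\begin{lemma}\label{weights}
Let $n$ be large and $m=2\binom n3$. There are distinct positive integers $c_1,\dots,c_m$, with sum at most $2^{m^2}$, having the following property. From a family $\mathcal F$ of $3$-subsets of $\{1,\dots,n\}$ one can compute in polynomial time an integer $c$ with $|c|\le2^{m^2}$, such that $\mathcal F$ contains an exact cover if and only if $c=\sum e_ic_i$ for some $e_i\in\{-1,0,1\}$.
\end{lemma}
\begin{proof}
Use integer vectors with one coordinate for each point and one for each $3$-subset. Each $3$-subset $S$ gives two vectors. The first has entry $1$ at $S$ and at its three points. The second has entry $1$ at $S$ only. The target has entry $1-\binom{n-1}2$ at each point, $-1$ at each $S\in\mathcal F$, and $-2$ at each $S\notin\mathcal F$.

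Let $e_S$ be the coefficient of the first vector. The coordinate $S$ allows exactly $e_S+1\in\{0,1\}$ if $S\in\mathcal F$, and exactly $e_S+1=0$ otherwise. The point coordinates say that $\sum_{S\ni i}(e_S+1)=1$ for every $i$. Now read the vectors as integers in base $n^2$. This loses nothing, since a combination differs from the target by less than $n^2$ in each coordinate.
\end{proof}

From now on $m$ is large, and asymptotic notation refers to $m\to\infty$. Put
\[
\delta=10^{-3},\qquad k=2m^{200},\qquad \gamma_j=2^{-jm^3}\quad(1\le j\le m^2).
\]
The constants $C_0,C_1,C_2,C_3,J$ below are independent of $m$ and are fixed in Section \ref{norms}. The results of this section hold for any values of them.

Let $\cP$ be the set of primes $D\equiv3\pmod8$ in $(k^{C_1}/2,k^{C_1}]$. For $D\in\cP$, the field $K_0=\Q(\sqrt{-D})\subset\mathbb C$ has odd class number $h_0\le D$. A Hecke character $\chi$ of $K_0$ has \emph{modulus $f$ and type $n$} if $\chi((\beta))=(\beta/|\beta|)^n$ whenever $\beta\equiv1\bmod f$.

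Let $P(x)$ be the set of primes of $K_0$ whose norm lies in $(x,2x]$ and is $\pm3\bmod8$. These have degree one and lie over rational primes that are inert in $F$. For $\log x\ge m$, the Siegel--Walfisz theorem gives $\sum_{\fl\in P(x)}\log\Nm\fl\sim x/2$. If $\chi$ is not real-valued and $Df(|n|+2)\le\exp((\log x)^{1/3})$, then
\begin{equation}\label{hecke}
\sum_{\fl\in P(x)}\chi(\fl)\log\Nm\fl\ll x\exp(-c_*\sqrt{\log x})
\end{equation}
with $c_*>0$ absolute. This is the prime number theorem for Hecke characters, uniform in the analytic conductor \cite[Theorems 5.13 and 5.35]{IK}. It is applied to $\chi$ and to its twist by $(\frac{8}{\Nm\,\cdot})$. Neither has an exceptional zero.

We also use Selberg's minorant \cite[Chapter 1]{Mo}. For an arc $I$, this is a trigonometric polynomial $\Psi\le1_I$ of degree $O(1/|I|)$, with bounded coefficients and $\widehat\Psi(0)\gg|I|$.

\begin{lemma}\label{design}
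For each $D\in\cP$ there are distinct primes $\ell_{ji}=\beta_{ji}\bar\beta_{ji}\le2^{m^{20}}$, for $1\le j\le m^2$ and $1\le i\le m$, such that $\beta_{ji}\in\OO_{K_0}$, each $\ell_{ji}$ is inert in $F$, and $\tau_{ji}=\beta_{ji}/\bar\beta_{ji}$ satisfies
\[
|\arg\tau_{ji}-c_i\gamma_j|\le\gamma_j/(10m).
\]
\end{lemma}
\begin{proof}
Let $I$ be an arc of length $2^{-m^6}$ centered at $c_i\gamma_j$, with minorant $\Psi$, and let $2x=2^{m^{20}}$. Expand
\[
\sum_{(\beta)\in P(x)}\Psi(\arg(\beta/\bar\beta))\log\Nm\beta
\]
in Hecke characters of modulus $1$. The trivial character contributes $\gg|I|x/h_0$. All the others are non-real, since $h_0$ is odd. By \eqref{hecke} they contribute $O(|I|^{-1}x\exp(-c_*\sqrt{\log x}))$ in total. So the sum is positive. The arcs are disjoint and lie in $(0,\pi)$, so the primes obtained are distinct.
\end{proof}

Put $f_D=\prod_{j,i}\ell_{ji}\le2^{m^{23}}$, and fix $\theta_0$ with $\cos2\theta_0=-1/3$. In the next lemma it is essential that $Y$ does not depend on $D$.

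\begin{lemma}\label{universal}
There is an odd positive integer $Y\le2^{m^{105}}$ with the following property. For every $D\in\cP$ there is $\mu_0\in K_0$ with
\[
\mu_0\bar\mu_0=1,\qquad Y\mu_0\in\OO_{K_0},\qquad\mu_0\equiv1\bmod f_D,\qquad|\arg\mu_0-\theta_0|\le k^{-C_3}.
\]
\end{lemma}
\begin{proof}
Let $\Psi$ be the minorant of the required arc, and let $x=2^{m^{80}}$ and $r=m^{24}$. Choose primes $p_1,\dots,p_r\equiv\pm3\bmod8$ in $(x,2x]$ independently, with probabilities proportional to $\log p$. For a character $\chi$ of $K_0$ of modulus $f_D$, put
\[
b_p(\chi)=\tfrac12\bigl(1+\operatorname{Re}\chi(\fl/\bar\fl)\bigr)\quad\text{if }p=\fl\bar\fl\text{ splits},\qquad b_p(\chi)=1\quad\text{otherwise}.
\]
Then $b_p(\chi)\ge0$. If $\chi$ has type $n$ with $0<|n|\le\deg\Psi$, then $\fl\mapsto\chi(\fl/\bar\fl)$ has type $2n$ and is non-real. By \eqref{hecke}, $b_p(\chi)$ then has mean $3/4+o(1)$. There are $2^{O(m^{23})}$ such pairs $(D,\chi)$. Hence we can fix $p_1,\dots,p_r$ so that the sum of $\prod_ib_{p_i}(\chi)$ over all these pairs is at most $2^{-m}$. Put $Y=\prod p_i$.

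Given $D$, form the random ideal $\mathfrak a=\prod(\fl_i/\bar\fl_i)^{e_i}$ over the split $p_i$. Here the $e_i$ are independent and equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. The mean of $\chi(\mathfrak a)$ is $\prod_ib_{p_i}(\chi)$. Let $H$ be the ray class number modulo $f_D$. By orthogonality, the probability that $\mathfrak a=(\mu_0)$ with $\mu_0\equiv1\bmod f_D$ and $\arg\mu_0$ in the arc is at least
\[
\frac1H\sum_n\widehat\Psi(n)\sum_{\chi\text{ of type }n}\prod_ib_{p_i}(\chi)\ \ge\ \frac1H\bigl(\widehat\Psi(0)-O(2^{-m})\bigr)>0 .
\]
We used that the terms of type $0$ are nonnegative and include the trivial character. Any such $\mu_0$ has norm $1$ and denominator dividing $Y$.
\end{proof}

\section{A norm equation}\label{norms}

Choose $\xi=\sqrt2^{\,k/2}(1+\sqrt2)^i$, with $i\in\Z$ such that $|\xi^2|_2\asymp2^{\delta k}$. Then $\Nm_{F/\Q}(\xi^2)=2^k$. The proof of the next lemma follows Linnik's treatment of the least quadratic nonresidue.

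\begin{lemma}\label{seed}
There are absolute constants $C_0,C_1$ such that the following holds for any fixed $C_3$ and all large $m$. There are $n\in\Z$ and $D\in\cP$ for which $y=(Yn/\xi)^2$ and $s=\xi^2-Y^2n^2$ satisfy:
\begin{enumerate}[\upshape (a)]
\item $3/4\le|y|_2\le3/4+k^{-C_3}$;
\item $\Nm_{F/\Q}(s)$ has at most $C_0$ prime factors, each exceeds $2^{m^{100}}$, and $-D$ is a nonzero square modulo each of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition (a) holds on an interval of $n$ of length $M=2^{\delta k/3}$. On that interval $s$ is totally positive, and
\[
Q(n)=\Nm_{F/\Q}(s)=2^k-\operatorname{Tr}(\xi^2)Y^2n^2+Y^4n^4
\]
lies in $(0,2^k]$. Modulo a prime $q$, the polynomial $Q$ has at most $\min(4,q-1)$ roots. Indeed $Q(0)=2^k$, and $Q(1)$ is odd. We apply the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}. It gives an absolute $c'>0$ such that $\gg M/(\log M)^4$ values of $n$ in the interval have $Q(n)$ free of primes below $M^{c'}$. Such a $Q(n)$ has at most $C_0=\lceil3/(c'\delta)\rceil$ prime factors.

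Call an odd squarefree $d$ with $1<d\le2^k$ \emph{bad} if $|\sum_{D\in\cP}(\frac Dd)|>2^{-C_0-1}\#\cP$. Put $\Delta=k^{C_1}$ and $r=\lceil2k/\log_2\Delta\rceil$. Apply the multiplicative large sieve \cite[Theorem 7.13]{IK} to the $r$th power of this character sum. It gives
\[
\#\{\text{bad }d\}\cdot(2^{-C_0-1}\#\cP)^{2r}\le(\Delta^r+4^k)\,r!\,(\#\cP)^r .
\]
So the number of bad $d$ is at most $(O(k))^r\le2^{3k/C_1}$.

Each $d>1$ divides $Q(n)$ for at most $4^{C_0}(M^{1-c'}+1)$ sifted values of $n$. Fix $C_1>9/(c'\delta)$. Then some sifted $Q(n)$ has no bad divisor. For this $n$,
\[
\sum_{D\in\cP}\prod_{q\mid Q(n)}\Bigl(1+\Bigl(\frac{-D}q\Bigr)\Bigr)\ge\#\cP/2>0 .
\]
No $D\in\cP$ divides $Q(n)$, so some $D$ satisfies (b).
\end{proof}

We now set $C_2=2C_0+2$ and $C_3=C_1(C_2+2)$, and fix $n$, $D$, $y$, $s$ as in Lemma \ref{seed}. Put $K=F(\sqrt{-D})$, with complex conjugation $\alpha\mapsto\bar\alpha$, and let $K^1=\{\tau\in K:\tau\bar\tau=1\}$.

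The prime $\fp$ is inert in $K$, and $D$ is prime in $F$ and ramified in $K$. Each $\ell_{ji}$ is prime in $F$ and splits in $K$. The element $s$ is totally positive and prime to $2Df_D$. It has at most $2C_0$ prime factors in $F$, all split in $K$, and $2^k/5\le\|s\|\le2^k$. The only elements of $K^1$ that are units at all odd primes are $\pm1$.

\begin{proposition}\label{phi}
There are $g_0\in R$ and $a_0\in\OO_K[1/2]$ such that $\varphi=sg_0^2$ satisfies:
\begin{enumerate}[\upshape (a)]
\item $a_0\bar a_0=1-\varphi$, and $Df_D$ divides $g_0$;
\item $|\varphi|_1\le2^{-3k+8\delta k}$, \ $1-O(k^{-C_3})\le|\varphi|_2<1$, \ and $2^{3k}\le|\varphi|_\fp\le2^{4k}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mu=\mu_0^2$, with $\mu_0$ from Lemma \ref{universal}. Put
\[
\alpha=1-y+y\mu,\qquad a_0=1+\alpha(\alpha-\bar\alpha).
\]
Both lie in $\OO_K[1/2]$, because $y\mu$ does. Write $|\beta|^2$ for $\beta\bar\beta$. Direct expansion gives $|\alpha|^2=1-y(1-y)|1-\mu|^2$, and $a_0\bar a_0=1-\varphi$ with
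\[
\varphi=|\alpha-\bar\alpha|^2(1-|\alpha|^2)=y^3(1-y)\,|1-\mu|^2\,|\mu-\bar\mu|^2 .
\]
Here $1-y=s/\xi^2$, so $\varphi/s=\xi^{-2}\cdot y|1-\mu|^2\cdot|y\mu-y\bar\mu|^2$ lies in $R$. Each of $|1-\mu|^2=|\mu_0-\bar\mu_0|^2$ and $|\mu-\bar\mu|^2$ is $D$ times a rational square. Since $y$ is a square, $\varphi/s=g_0^2$ with $g_0\in R$. We have $\mu\equiv\bar\mu$ modulo $f_D$ and modulo $\sqrt{-D}$. This proves (a).

We have $|y|_1\asymp2^{-k+2\delta k}$, which gives the bound on $|\varphi|_1$. At $y=3/4$ and $\operatorname{Re}\mu=-1/3$, the formula for $\varphi$ has the value $\frac{27}{256}\cdot\frac83\cdot\frac{32}9=1$. This gives the lower bound on $|\varphi|_2$. The upper bound holds because $\varphi$ and $1-\varphi=a_0\bar a_0\ne0$ are totally positive. Finally, $|y|_\fp=2^k$ and $\mu$ is a unit at $\fp$, so $|\varphi|_\fp\le2^{4k}$. The lower bound on $|\varphi|_\fp$ follows from $\|\varphi\|\ge\|s\|$.
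\end{proof}

Next we raise $\varphi$ to a high power while keeping $1-\varphi$ a norm. For exponent $3$, this is the identity behind Grover's fixed-point search \cite{Gr}. Put $d=(D-1)/2$ and
\[
A(X)=\prod_{(r/D)=1}(1-\zeta_D^rX)\in\OO_{K_0}[X],\qquad\text{so that}\qquad A\bar A=\frac{1-X^D}{1-X}.
\]
Fix an integer $J\ge C_2+4$ with $J-C_2-1\ge(1-\eta)(J+1)$. Set
\[
E=D^J,\qquad\Phi=\varphi^E=sg^2,\qquad g=g_0^Es^{(E-1)/2},\qquad a_i=A(\varphi^{D^{i-1}})\quad(1\le i\le J).
\]
Then $\prod_{i=0}^Ja_i\bar a_i=1-\Phi$.

The elements $\varphi,\ a_0\bar a_0,\ a_1,\bar a_1,\dots,a_J,\bar a_J$ are pairwise coprime in $\OO_K[1/2]$. Indeed, a prime dividing $a_i\bar a_i$ does not divide $\varphi$, and so does not divide $D$. Modulo that prime, $\varphi$ has order exactly $D^i$, and $A$ and $\bar A$ have no common root.

Finally put
\[
N=2^{4kE},\qquad\log_2Z=D^{J-C_2-1},\qquad t=-\val_\fp\Phi,\qquad\rho=|\Phi|_1^{1/2}.
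\]
Both $\log N$ and $\log(1/\rho)$ are polynomial in $m$. We have $Z=N^{o(1)}$, while $2^{O(k\log k)}$ and $2^{O(D^2)}$ are $Z^{o(1)}$. Proposition \ref{phi} and the bound $\|1-\varphi\|\ge1$ give
\begin{equation}\label{sizes}
\rho^2\le N^{-3/4+2\delta},\quad2^t\le N,\quad|\Phi|_2\ge Z^{-1},\quad|1-\Phi|_2\ge2^{-4k},\quad\|s^{(E-1)/2}\|=N^{1/8-o(1)}.
\end{equation}

\section{Lattices containing a circle of words}\label{lattices}

Let $B=K\oplus K\bj$, with $\bj^2=-s$ and $\bj\alpha=\bar\alpha\bj$. This algebra ramifies at both real places. It splits at every finite prime other than $D$. At primes dividing $s$ this is because $K$ splits there. At the remaining primes it is because $K$ is unramified and $s$ is a unit. By reciprocity it splits at $D$ as well, so $B\cong\HH$.

The order $\OO_0=\OO_K\oplus\OO_K\bj$ has reduced discriminant $Ds$. Fix a maximal order $\OO'\supseteq\OO_0$. Then $Ds\,\OO'\subseteq\OO_0$. We define a lattice $L$ by making three choices.

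\begin{enumerate}[\upshape (1)]
\item Form $a$ from $a_0a_1\cdots a_J$ by replacing some of the $C_2$ factors $a_{J-C_2},\dots,a_{J-1}$ by their conjugates. Then $a\bar a=1-\Phi$.
\item Choose a scale $j\le m^2$. Call the primes $\ell_{j1},\dots,\ell_{jm}$ \emph{active}, let $l$ be their product, and put $g'=g/l$. The odd primes dividing $g'$ are those dividing $\varphi$. Their number $\omega$ is at most $4k$.
\item For each odd $\fq\mid\varphi$, choose a vertex $v_\fq$ at distance $e_\fq=\val_\fq g'$ from the vertex $\OO'_\fq$, subject to the following restriction.
\end{enumerate}

Suppose that $\fq$ splits in $K$ and $\fq\nmid s$. Identify $\OO'_\fq$ with $M_2(\OO_{F,\fq})$ so that $K$ is diagonal and $\bj=\left[\begin{smallmatrix}0&1\\-s&0\end{smallmatrix}\right]$. We then require $v_\fq$ to be the vertex of a lattice
\begin{equation}\label{vertex}
\{(x_1,x_2)\in\OO_{F,\fq}^2:x_2\equiv\kappa x_1\bmod\fq^{e_\fq}\},\qquad\kappa\text{ a unit}.
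\end{equation}
At the other primes $\fq\mid\varphi$ there is no restriction. A \emph{random} choice in (3) means that the $v_\fq$ are independent and uniform among the allowed vertices.

Let $L$ be the lattice with $L_\fq=\OO_{v_\fq}a$ at odd $\fq\mid\varphi$, and $L_\fq=\OO'_\fq=\OO_{0,\fq}$ at all other finite primes. It is normal, since $a$ is a unit at the primes dividing $\varphi$. Consider the circle of radius $\rho$
\[
\mathcal C=\{a+ge^{i\theta}\bj:\theta\in\R\}
\]
in the unit sphere of $B\otimes_F\R$.

\begin{lemma}\label{complete}
If $\tau=\prod_i\tau_{ji}^{e_i}$ with $e_i\in\{-1,0,1\}$, then $x=a+g\tau\bj$ is a word of $L$ of norm $1$ and height at most $t$.
\end{lemma}
\begin{proof}
We have $\nrd x=1-\Phi+sg^2=1$, and $l\tau\in\OO_K$. So $x\in\OO_0[1/2]$. At odd $\fq\mid\varphi$ we have
\[
xa^{-1}=1+g'\cdot l\tau\bar a^{-1}\bj\in1+\fq^{e_\fq}\OO'_\fq\subseteq\OO_{v_\fq}.
\]
At $\fp$, both $a$ and $g\tau$ have valuation $-t/2$.
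\end{proof}

The next two sections prove the following partial converse.

\begin{proposition}\label{sound}
The three choices can be made so that the following holds. Let $x$ be a word of $L$ with $\hgt(x)\le t+\log_2Z$, such that $x/\sqrt{\nrd x}$ is within $\rho$ of $\mathcal C$. Then $\nrd x=1$ and $x=az+g\tau\bj$ with $z,\tau\in K^1$. Moreover
\[
\tau=\sigma\prod_i\tau_{ji}^{e_i},\qquad e_i\in\{-1,0,1\},\qquad|\arg\sigma|\notin[\gamma_j/10,\ 2^{m^2+2}\gamma_j].
\]
\end{proposition}

\section{Pad\'e approximants}\label{pade}

Write elements of $K$ as $z=u+h\sqrt{-D}$, with $u,h\in F$. Put $\psi=\varphi^{E/D}$, so that $\psi^D=\Phi$ and $a_J=A(\psi)$.

\begin{definition}
Let $\Lambda$ be the $R$-module of all $z\in K$ such that
\begin{enumerate}[\upshape (a)]
\item $(1-\psi)a_Jz$ is integral at the odd primes not dividing $\varphi$;
\item $u$ and $Dgh$ are integral at the odd primes dividing $\varphi$.
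\end{enumerate}
For $\nu\in\{1,2+\sqrt2\}$, let $\cB_\nu$ be the set of $z\in K$ with
\[
|u-\sqrt\nu|_1\le Z\rho^2,\qquad|h|_1\le Z\rho,\qquad|u|_2,\ |h|_2,\ |u|_\fp,\ |h|_\fp\le Z .
\]
\end{definition}

These sets do not depend on the three choices of Section \ref{lattices}. To count their common points we need two polynomials. The degree bound below comes from the logarithmic-derivative argument of Stothers and Mason.

\begin{lemma}\label{poly}
There are $P_1,P_2\in\OO_{K_0}[X]$, linearly independent over $\Q(X)$ and with coefficients of size $2^{O(D^2)}$, such that
\[
X^d\mid A\bar P_i+\bar AP_i,\qquad\deg P_1\le d/2,\qquad\deg P_2\le(2d+1)/3 .
\]
\end{lemma}
\begin{proof}
The polynomials $P\in K_0[X]$ with $X^d\mid A\bar P+\bar AP$ form a $\Q[X]$-submodule of $K_0[X]\cong\Q[X]^2$. Its codimension is $d$, since $A(0)=1$. So it has a reduced basis with degrees $d_1\le d_2$ and $d_1+d_2=d$. We claim that $d_1\ge(d-1)/3$.

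Let $P=X^iP_0$ be a nonzero element of degree $e$, with $P_0(0)\ne0$. We may assume $i<d$. Write
\[
2A\bar P_0=X^{d-i}Q+\sqrt{-D}\,V,\qquad Q,V\in\Q[X],\qquad\deg V\le d+e-i .
\]
Taking norms and using $A\bar A=(1-X^D)/(1-X)$ gives
\[
G:=\frac{D(1-X)V^2}{4P_0\bar P_0}\equiv1\pmod{X^{2(d-i)}}.
\]
The function $G$ has odd order at $X=1$, so it is not constant. Hence $G'/G$ is nonzero and vanishes to order at least $2(d-i)-1$ at $0$. Over the denominator $(1-X)VP_0\bar P_0$, its numerator has degree at most $d+3(e-i)$. Therefore $3e\ge d-1$, which proves the claim.

The elements of degree at most $d_1$, or at most $d_2$, are the solutions of a linear system in $O(D)$ unknowns with integer coefficients of size $2^{O(D)}$. By Cramer's rule, each solution space has an integral basis of size $2^{O(D^2)}$. Choose $P_1$ and $P_2$ from these bases.
\end{proof}

\begin{proposition}\label{spacing}
Let $0\ne w\in R$. A coset of $w\Lambda$ in $\Lambda$ contains at most
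\[
\bigl(1+N^{3\delta}/\|w\|\bigr)\bigl(1+N^{1/12+3\delta}/\|w\|\bigr)
\]
points of $\cB_\nu$. It contains at most one if $\|w\|>N^{1/10}$.
\end{proposition}
\begin{proof}
For $P=P_1,P_2$, write $2A\bar P=X^dQ+\sqrt{-D}\,V$ with $Q,V\in\Z[X]$. Define
\[
\lambda_P(z)=D\psi(1-\psi)\bigl(V(\psi)u+\psi^dQ(\psi)h\bigr).
\]
This is the coefficient of $\sqrt{-D}$ in $2D\psi(1-\psi)\bar P(\psi)a_Jz$. So for $z\in\Lambda$ it is integral at the odd primes not dividing $\varphi$. It is also integral at those dividing $\varphi$, because $g\mid\psi^{d+1}$. Thus $\lambda_P(\Lambda)\subseteq R$.

The polynomial $(P_1\bar P_2-\bar P_1P_2)/\sqrt{-D}\in\Z[X]$ is nonzero, with coefficients at most $Z$. Since $|\psi|_\fp>Z^2$, it does not vanish at $\psi$. Hence $z\mapsto(\lambda_{P_1}(z),\lambda_{P_2}(z))$ is injective.

Let $z,z'\in\cB_\nu$. We have $|\psi^{d+1}|_1\le\rho$, $|\psi|_2<1$, and $|\psi|_\fp\le N^{1/D}$. So the absolute values of $\lambda_P(z-z')$ at the places $1$, $2$, $\fp$ are at most
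\[
\rho^2N^{o(1)},\qquad N^{o(1)},\qquad N^{1/2+(\deg P)/D+o(1)} .
\]
By \eqref{sizes}, the product of these bounds is at most $N^{(\deg P)/D-1/4+2\delta+o(1)}$. This is at most $N^{3\delta}$ for $P_1$, and at most $N^{1/12+3\delta}$ for $P_2$. Apply Lemma \ref{box} to each form. If $\|w\|>N^{1/10}$, each form takes only one value.
\end{proof}

\section{Words near the circle}\label{near}

For the moment let $a$ and $j$ be arbitrary. Call $x\in B$ a \emph{candidate} if it satisfies the hypotheses of Proposition \ref{sound} for at least one choice of the vertices $v_\fq$. Heights do not depend on that choice. For a candidate, write
\[
x=az+b\bj,\qquad\nu=\nrd x,\qquad n(\nu,z)=\frac{\nu-(1-\Phi)z\bar z}{\Phi}=\frac{sb\bar b}{\Phi}.
\]

\begin{lemma}\label{inbox}
A candidate has $z\in\Lambda\cap\cB_\nu$, and $n=n(\nu,z)$ satisfies
\begin{equation}\label{nsize}
|n|_1\le16,\qquad|n|_2\le Z,\qquad|n|_\fp\le Z .
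\end{equation}
\end{lemma}
\begin{proof}
At odd primes not dividing $\varphi$, the element $az$ is integral, and $a$ divides $(1-\psi)a_J$. At odd $\fq\mid\varphi$, we have
\[
xa^{-1}=z+b\bar a^{-1}\bj\in\OO_{v_\fq}\subseteq\fq^{-e_\fq}\OO'_\fq .
\]
The reduced traces of $xa^{-1}$ and $\sqrt{-D}\,xa^{-1}$ are $2u$ and $-2Dh$. So $u$ and $Dgh$ are integral at $\fq$, and $z\in\Lambda$.

At the first real place, $z=\sqrt\nu+O(\rho)$ and $sb\bar b\le4\nu\rho^2$. Hence $z\bar z=\nu+O(\rho^2)$, $h=O(\rho)$, and $u=\sqrt\nu+O(\rho^2)$. At the second real place, $(1-\Phi)z\bar z$ and $sb\bar b$ lie in $[0,1]$, and we use \eqref{sizes}. At $\fp$, the height bound says that $az$ and $b$ have valuation at least $-(t+\log_2Z)/2$, while $a$ has valuation $-t/2$. These facts give all the stated bounds.
\end{proof}

The next lemma says that a candidate is unlikely to lie in a random lattice unless it satisfies strong congruences.

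\begin{lemma}\label{weight}
To each candidate $x$ one can attach a divisor $w$ of $g'$ in $R$ so that, with $W=\|g'/w\|$:
\begin{enumerate}[\upshape (a)]
\item $x\in L[1/2]$ with probability at most $3^\omega/W$;
\item $u^2\equiv\nu$ and $Dgh\equiv0$ modulo $w^2$, locally at the odd primes dividing $\varphi$;
\item $b'=bg'Ds/w^2$ lies in $\OO_K[1/2]$, and $b'\bar b'=n(\nu,z)(g'/w)^4(Dsl)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an odd $\fq\mid\varphi$ of norm $q$, and write $e=e_\fq$. Root the tree at $\OO'_\fq$. Let $S$ be the set of allowed vertices $v$ with $xa^{-1}\in\OO_v$, which is nonempty. Let $i\le e$ be the least depth of the median of three elements of $S$, with repetitions allowed. Define $w$ by $\val_\fq w=e-i$ at each such $\fq$.

If $i\ge1$, the elements of $S$ have at most two ancestors at depth $i$. The ancestor of a random allowed vertex is uniform among at least $(q-1)q^{i-1}$ vertices. So $v_\fq\in S$ with probability at most $3q^{-i}$, a bound that also holds for $i=0$. This proves (a).

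Let $v$ be a median of depth $i$, and put $x_0=xa^{-1}-u$, which has trace $0$. By Lemma \ref{three}, or trivially if $i=e$,
\[
x_0\in\fq^{e-i}\OO_v\subseteq\fq^{e-2i}\OO'_\fq .
\]
The first inclusion gives $\nrd x_0=\nu/(1-\Phi)-u^2\in\fq^{2(e-i)}$, and $\Phi\in\fq^{2e}$. The second shows that $Dh$ and $Dsb$ have valuation at least $e-2i$. This proves (b), and the integrality of $b'$ at $\fq$. At the other odd primes $b$ is integral. The formula for $b'\bar b'$ follows from $\Phi=sg'^2l^2$.
\end{proof}

\begin{lemma}\label{large}
The expected number of candidates with $W>Z$ that lie in $L[1/2]$ is $o(1)$.
\end{lemma}
\begin{proof}
Up to units there are at most $(4kE+1)^{4k}=Z^{o(1)}$ divisors $w$. Also $6^\omega=Z^{o(1)}$. Fix $w$ and $\nu$. By Lemma \ref{weight}(b), $z$ lies in one of at most $2^\omega$ cosets of $w^2\Lambda$.

Given $z$, the norm $b'\bar b'$ is determined, and $\|b'\bar b'\|\le W^4Z^3$ by \eqref{nsize}. The number of elements of $\OO_K[1/2]$ with a given nonzero relative norm is at most twice the number of ideals of $R$ dividing it. By the divisor bound there are $O((W^4Z^3)^\delta)$ choices of $b$.

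Suppose that $\|w\|>N^{1/20}$. By Proposition \ref{spacing}, each coset contains at most one $z$. So this $w$ contributes at most $Z^{3\delta+o(1)}W^{4\delta-1}\le Z^{-1/2}$.

Suppose instead that $\|w\|\le N^{1/20}$. By \eqref{sizes}, $\|w\|^{-1}N^{1/8-o(1)}\le W\le N$. By Proposition \ref{spacing}, this $w$ contributes at most
\[
N^{10\delta+o(1)}\Bigl(1+\frac{N^{1/12}}{\|w\|^2}\Bigr)\frac{\|w\|}{N^{1/8}}\le N^{-1/24+10\delta+o(1)} .
\]
Summing over $w$ and $\nu$ proves the lemma.
\end{proof}

\begin{definition}
Put $w_0=s^{(E-1)/2}$. Let $\cZ$ be the set of pairs $(\nu,z)$, with $z\in\Lambda\cap\cB_\nu$, such that
\begin{enumerate}[\upshape (a)]
\item $u^2\equiv\nu$ and $Dgh\equiv0$ modulo $w_0$, locally at the primes dividing $s$;
\item $n(\nu,z)$ satisfies \eqref{nsize}, and equals $r_1/r_2$ with $r_1,r_2\in R$ and $\|r_2\|\le Z^5$.
\end{enumerate}
\end{definition}

The set $\cZ$ depends on none of the three choices. For each $\nu$, condition (a) confines $z$ to at most $2^{2C_0}$ cosets of $w_0\Lambda$. So \eqref{sizes} and Proposition \ref{spacing} give
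\[
\#\cZ\le2^{2C_0+1}.
\]
Every candidate with $W\le Z$ has $(\nu,z)\in\cZ$. Indeed, in that case $\val_\fq(g'/w)\le\log_2Z\le(E-1)/4$ for all odd $\fq$. Hence $w_0\mid w^2$, and Lemmas \ref{inbox} and \ref{weight} give both conditions.

\begin{lemma}\label{flip}
We can choose $a$ so that, for every $j$, all candidates with $W\le Z$ have $\nu=1$, $z\in K^1$, and $b=g\tau$ with $\tau\in K^1$.
\end{lemma}
\begin{proof}
Let $(\nu,z)\in\cZ$ and $J-C_2\le i\le J-1$. Suppose that both $a_iz$ and $\bar a_iz$ are integral at the odd primes dividing $a_i\bar a_i$. By coprimality, $z$ is integral there. Since $\Phi\equiv1\bmod a_i\bar a_i$, the definition of $n(\nu,z)$ shows that $a_i\bar a_i$ divides $r_2\nu-r_1$. But
\[
\|r_2\nu-r_1\|\le Z^8,\qquad\|a_i\bar a_i\|\ge|\varphi|_\fp^{(D-1)D^{i-1}}\ge Z^k .
\]
The second bound holds because $a_i\bar a_i\ge1$ at both real places. Hence $n(\nu,z)=\nu$, which means that $z\bar z=\nu$. As $\fp$ is inert in $K$, this forces $\nu=1$.

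Now take a pair in $\cZ$ that is not of the form $(1,z)$ with $z\in K^1$. For each of the $C_2$ indices $i$, at most one of the choices $a_i$, $\bar a_i$ makes $az$ integral at the odd primes dividing $a_i\bar a_i$. So the pair can come from a candidate for at most one of the $2^{C_2}$ choices of $a$. Since $\#\cZ<2^{C_2}$, some choice of $a$ excludes all such pairs. For the remaining pairs, $sb\bar b=\Phi=sg^2$.
\end{proof}

Fix this $a$, and let $\cZ_1$ be the set of $z\in K^1$ with $(1,z)\in\cZ$. Call an odd prime $\fq\mid\varphi$ \emph{deficient for $z$} if it splits in $K$, does not divide $s$, and $\val_\fq h<\val_\fq g$. This notion does not depend on $j$.

Consider a candidate $x=az+g\tau\bj$ with $z\in\cZ_1$. The element $\tau$ is a unit at every prime that does not split in $K$. It is also a unit at odd primes not dividing $\varphi$, since $g\tau$ is integral there. At a split prime $\fq$, the valuations of $\tau$ at the two primes above $\fq$ are $\pm o_\fq$ for some $o_\fq\ge0$. By Lemma \ref{weight}(c), $o_\fq=O(kE)=m^{O(1)}$.

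\begin{lemma}\label{local}
Let $\fq\mid\varphi$ be split, with $\fq\nmid s$, and let $q$ be its norm.
\begin{enumerate}[\upshape (a)]
\item If $\fq$ is not deficient, then $o_\fq\le1$ when $\fq$ is active, and $o_\fq=0$ otherwise.
\item If $\fq$ is deficient and inactive, then $o_\fq=\val_\fq(g/h)$. In that case $xa^{-1}\in\OO_{v_\fq}$ with probability at most $1/(q-1)$.
\item If $\fq$ is deficient and active, then $o_\fq\le1$ when $\val_\fq(g/h)=1$, and $o_\fq=\val_\fq(g/h)$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\tau=\operatorname{diag}(\tau_+,\tau_+^{-1})$. Suppose that $xa^{-1}=z+g\tau\bar a^{-1}\bj$ preserves the lattice \eqref{vertex}. Applying it to $(1,\kappa)$ and dividing by $g$ gives
\[
\epsilon_1\tau_+^{-1}+\epsilon_2(h/g)\kappa+\epsilon_3\tau_+\kappa^2\in\fq^{-\val_\fq l},
\]
where the $\epsilon_i$ are units independent of $\kappa$. If the least valuation of the three terms is below $-\val_\fq l$, it must be attained at least twice. This gives the assertions about $o_\fq$. In case (b), the middle term must cancel against one outer term to leading order. That determines $\kappa$ modulo $\fq$.
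\end{proof}

\begin{proof}[Proof of Proposition \ref{sound}]
Let $\Sigma$ consist of the primes dividing $s$, together with the deficient primes of each $z\in\cZ_1$ that has fewer than $3m$ of them. Then $r=\#\Sigma=O(m)$. Let $\mathcal S$ be the set of $\sigma\in K^1$ that are units outside $\Sigma$ and whose valuations obey the bound $O(kE)$ above. Neither set depends on $j$.

We first choose $j\le r+1\le m^2$ so that no $\sigma\in\mathcal S$ satisfies
\[
\gamma_j/10\le|\arg\sigma|\le2^{m^2+2}\gamma_j .
\]
Suppose this is impossible, and take such a $\sigma_j$ for each $j\le r+1$. Their valuation vectors lie in $\Z^r$. By Cramer's rule they satisfy a nontrivial integer relation with coefficients of size $2^{O(m\log m)}$. Doubling it gives $\prod\sigma_j^{n_j}=1$, with $|n_j|\le2^{m^2}$ and not all $n_j$ zero. So $\sum n_j\arg\sigma_j\in2\pi\Z$. This sum has absolute value less than $1$, so it is $0$. But $\gamma_{j+1}=2^{-m^3}\gamma_j$, so its first nonzero term is larger than all the rest together. This is a contradiction.

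Fix this $j$, and choose the vertices at random. Suppose that $z\in\cZ_1$ has at least $3m$ deficient primes. Then the number $r'$ of inactive deficient primes is at least $2m$. The element $\tau$ is determined up to sign by its valuations. By Lemma \ref{local} there are at most $3^m2^{r'}m^{O(1)}$ candidates $az+g\tau\bj$, where the last factor accounts for the primes dividing $s$. Each lies in $L[1/2]$ with probability at most $6^{-r'}$. So the expected number in $L[1/2]$ is at most $3^{-m}m^{O(1)}=o(1)$.

Combining this with Lemma \ref{large}, we can fix the vertices so that every candidate in $L[1/2]$ has $W\le Z$ and has fewer than $3m$ deficient primes. By Lemma \ref{flip}, each such candidate has norm $1$ and the form $az+g\tau\bj$. By Lemma \ref{local}(a), outside $\Sigma$ the element $\tau$ has nonzero valuation only at active primes, and there the valuation is $\pm1$. Hence $\tau=\sigma\prod_i\tau_{ji}^{e_i}$ with $e_i\in\{-1,0,1\}$ and $\sigma\in\mathcal S$. The choice of $j$ completes the proof.
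\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Consider instances of exact cover by $3$-sets on $n$ points. We may assume that $n$ is large. Let $m$ and $c_1,\dots,c_m$ be as in Lemma \ref{weights}. Take $a$, $j$, $L$ from Proposition \ref{sound}, and take $\iota$ from Proposition \ref{dictionary}. Put $\gamma=\gamma_j$.

The advice consists of $t$, $j$, a rational $\varepsilon\in[\rho\gamma/5,\rho\gamma/4]$, and rational approximations to the three vectors $\iota(a)$, $\iota(g\bj)$, $\iota(gi\bj)$ in $\R^4$, with error at most $10^{-4}\rho\gamma$. It depends only on $n$ and has polynomial length. By \eqref{sizes},
\[
t\le\log_2N\le2.7\log_2(1/\varepsilon).
\]
Also $t\le4kD^J\le D^{J+1}$, so the choice of $J$ gives $\log_2Z\ge t^{1-\eta}$.

Given a family $\mathcal F$, compute the integer $c$ of Lemma \ref{weights}. Then compute $U\in\SUT$ within $\rho\gamma/100$ of
\[
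U_0=\iota\bigl(a+ge^{ic\gamma}\bj\bigr),
\]
and output $(U,\varepsilon,t)$. This takes polynomial time.

Suppose that $\mathcal F$ contains an exact cover. Then $c=\sum e_ic_i$ with $e_i\in\{-1,0,1\}$. By Lemma \ref{design}, the element $\tau=\prod\tau_{ji}^{e_i}$ has $|\arg\tau-c\gamma|\le\gamma/10$. By Lemma \ref{complete} and Proposition \ref{dictionary}, $V=\iota(a+g\tau\bj)$ lies in $\G_8$ and has $T$-count at most $t$. Moreover
\[
\|U-V\|_{\rm op}\le\rho\gamma/10+\rho\gamma/100\le\varepsilon .
\]
So case (a) holds.

Conversely, suppose that $\cT_\varepsilon(U)\le t+t^{1-\eta}$. By Proposition \ref{dictionary}, there is a word $x$ of $L$, of height at most $t+\log_2Z$, with $\iota(x)/\sqrt{\nrd x}$ within $0.26\rho\gamma$ of $U_0$. By Proposition \ref{sound}, $\nrd x=1$ and $x=az+g\tau\bj$, where $\tau=\sigma\prod\tau_{ji}^{e_i}$.

Comparing $\bj$-components gives $|\tau-e^{ic\gamma}|\le0.26\gamma$, so $|\arg\tau-c\gamma|\le0.3\gamma$. Lemma \ref{design} now yields
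\[
\Bigl|\arg\sigma-\Bigl(c-\sum_ie_ic_i\Bigr)\gamma\Bigr|\le0.4\gamma .
\]
In particular $|\arg\sigma|\le2^{m^2+2}\gamma$. So Proposition \ref{sound} forces $|\arg\sigma|<\gamma/10$. It follows that the integer $c-\sum e_ic_i$ has absolute value less than $1$, and hence is $0$. Thus $\mathcal F$ contains an exact cover.

Therefore case (b) holds whenever $\mathcal F$ contains no exact cover. This proves Theorem \ref{main}. \qed

\begin{remark}
The advice comes from existence arguments, notably Lemma \ref{universal}, and we have not shown that it can be computed efficiently. We also do not know whether $\cT_\varepsilon(U)$ is hard to approximate within some constant factor greater than $1$. The obstacle is Lemma \ref{flip}, which needs $Z$ to be small compared with the factors $a_i$ for $i<J$.
\end{remark}

\end{document}
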